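\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thrm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ad}{ad}

\title{\textbf{On the Johnson cokernels beyond the stable range and flux maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
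For $2 \leq k \leq n-2$, the image of the $k$-th Johnson homomorphism of the automorphism group of a free group $F_n$ is the kernel of the trace map.
In this paper, we show that over $\Z$ this description fails in every rank $n \geq 4$, in all degrees outside a set of density zero.
To do this, we construct new obstructions, the flux maps, from the invariant volume form on the space of $\mathrm{SL}(2)$-representations of $F_n$.

Next, we apply the same volume form to the lifting problem for primitive elements.
In every rank $n \geq 2$, we give a primitive element of a free nilpotent group which does not come from a primitive element of $F_n$.
For odd $p$, we show that the closure of the set of primitive elements of $F_n$ has measure zero in the free pro-$p$ group.
Finally, we show that the rational Johnson image of a closed surface of fixed genus is exponentially smaller than its target.
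\end{abstract}

\section{Introduction}

Let $F_n$ be the free group on $x_1, \ldots, x_n$, with abelianization $H$ and lower central series $\Gamma_n(1) \supset \Gamma_n(2) \supset \cdots$.
The automorphisms of $F_n$ which act trivially on the free nilpotent group $N_{n,k} := F_n/\Gamma_n(k+1)$ form the $k$-th term $\cA_n(k)$ of the Johnson filtration.
Its graded quotients are embedded in the derivation algebra of the free Lie algebra $\cL_n$ by the Johnson homomorphisms
\[ \tau_k : \cA_n(k)/\cA_n(k+1) \hookrightarrow H^* \otimes_{\Z} \cL_n(k+1). \]
An automorphism of a free nilpotent group is called tame if it is induced from $\Aut F_n$.
The target of $\tau_k$ is the kernel of $\Aut N_{n,k+1} \rightarrow \Aut N_{n,k}$, and the image of $\tau_k$ is the group of tame elements of this kernel.
The problem of determining this image goes back to Andreadakis \cite{And}.

\vspace{0.5em}

The known obstruction is a divergence.
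Let $\cC_n(k)$ be the group of coinvariants of $H^{\otimes k}$ under cyclic permutations of the factors.
Contraction gives the trace map
\[ \Tr_k : H^* \otimes_{\Z} \cL_n(k+1) \rightarrow \cC_n(k), \]
which refines Morita's trace \cite{Mo1}.
By the Jacobian criterion of Bryant, Gupta, Levin and Mochizuki \cite{BGLM}, it vanishes on $\Img(\tau_k)$ for $k \geq 2$.
Satoh \cite{S03, S12} and Darn\'{e} \cite{Dar} proved that
\begin{equation}\label{eq-stable}
 \Img(\tau_k) = \Ker(\Tr_k)
\end{equation}
in the stable range $n \geq k+2$. (See also Massuyeau and Sakasai \cite{MS} for the rational case.)
Enomoto and Satoh \cite{ES} gave the irreducible decompositions of the stable rational image and cokernel.
Outside the stable range, much less is known.
For instance, Kassabov \cite{Kas} found generators of the rational derivation algebra up to degree $n(n-1)$.
To our knowledge, no element of $\Ker(\Tr_k)$ outside $\Img(\tau_k)$ has been found for any $n \geq 4$.

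\vspace{0.5em}

It is therefore natural to ask whether (\ref{eq-stable}) holds in all degrees once the rank is large enough.
The main purpose of the paper is to show that the answer is negative in every rank $n \geq 4$.

\begin{thrm}[$=$ Theorem \ref{T-main}]\label{I-1}
Let $n \geq 4$, and let $m \geq 3$ be an odd divisor of $k+3n$ such that $k \geq 6nm$.
Set $r := \lfloor (k-6nm)/(4m) \rfloor$. Then there is a surjective homomorphism
\[ \Ker(\Tr_k)/\Img(\tau_k) \rightarrow (\Z/m\Z)^{\binom{r+n-2}{n-2}}. \]
In particular, for each $n \geq 4$, we have $\Img(\tau_k) \neq \Ker(\Tr_k)$ for all $k$ outside a set of density zero.
\end{thrm}

As a consequence, in every rank $n \geq 4$ there are automorphisms of free nilpotent groups which are not tame, but become tame after adding generators.
(See Corollary \ref{C-stably}.)

\vspace{0.5em}

The proof rests on a secondary invariant.
A derivation of $\cL_n$ defines a polynomial vector field on the space of $n$-tuples in $\mathfrak{sl}_2$ modulo conjugation.
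If its trace vanishes, then the contraction of this field with the volume form is closed.
We show that for an element of $\Img(\tau_k)$ this form is even \emph{exact}, modulo any odd prime power.
Then we write down elements of $\Ker(\Tr_k)$ for which it is not exact.

Several ingredients of this argument are classical.
The invariant is modelled on the flux homomorphism of Calabi and Thurston. (See \cite{Ban}.)
The difference between closed and exact forms in characteristic $p$ is described by Cartier's operator \cite{Car}, and is familiar from the Lie algebras of Cartan type \cite{KS}.
The invariant volume on character varieties of $F_n$ was studied by Goldman \cite{Gol}, and $\mathrm{SL}(2)$-characters were related to the Johnson filtration by Hatakenaka and Satoh \cite{HS}.
For mapping class groups of large genus, Faes \cite{Fae} found $2$-torsion in the Johnson cokernels by a different method.

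\vspace{0.5em}

Next, we consider primitive elements, that is, members of a basis.
Gupta and Gupta \cite{GG} studied whether a primitive element of $N_{n,c}$ lifts to a primitive element of $F_n$, and showed that it does if $n$ is large compared with $c$.
We know of no earlier example with $n \geq 4$ where it does not.

\begin{thrm}[$=$ Theorem \ref{T-prim}]\label{I-2}
Let $n \geq 2$.
\begin{enumerate}
\item[$(1)$] For any $c \geq 12n-13$, there is a primitive element of $N_{n,c}$ which is not the image of a primitive element of $F_n$.
\item[$(2)$] For any odd prime $p$, the closure of the set of primitive elements of $F_n$ in the pro-$p$ completion of $F_n$ has Haar measure zero.
\end{enumerate}
\end{thrm}

By contrast, the primitive elements of the free pro-$p$ group itself form a set of measure $1-p^{-n}$.
The same computation shows that $\Tr_k$, which is onto in the stable range, fails to be onto in infinitely many degrees.
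(See Proposition \ref{P-onto}.)

\vspace{0.5em}

Finally, we turn to a closed surface of fixed genus $g$, where a short counting argument gives a rational result.
Let $\mathfrak{h}_g(k)$ and $\mathfrak{m}_g(k)$ be the target and the image of the $k$-th rational Johnson homomorphism of its mapping class group.

\begin{thrm}[$=$ Theorem \ref{T-surf}]\label{I-3}
Let $g \geq 3$ and $\Lambda := g+\sqrt{g^2-1}$. There is a constant $\Lambda' < \Lambda$ such that, as $k \rightarrow \infty$,
\[ \dim \mathfrak{m}_g(k) = O\big((\Lambda')^k\big), \qquad \dim \mathfrak{h}_g(k)/\mathfrak{m}_g(k) \sim (\Lambda^2-1) \frac{\Lambda^k}{k^2}. \]
\end{thrm}

We should remark that Theorem \ref{I-1} is a statement over $\Z$.
We do not know whether the classes we construct have finite order.
Thus we settle neither the rational version of (\ref{eq-stable}) nor Morita's conjecture \cite{Mo3} on the abelianization of the derivation algebra.

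\tableofcontents

\section{Preliminaries}\label{S-Pre}

In this section, we fix notation, recall the Johnson homomorphisms and the trace maps, and prepare a test for exactness of differential forms.

\subsection{Notation and conventions}

\begin{itemize}
\item Automorphisms of a group act from the right, and $[x,y] := xyx^{-1}y^{-1}$ in a group.
\item We identify $\cL_n = \bigoplus_k \cL_n(k)$, where $\cL_n(k) := \Gamma_n(k)/\Gamma_n(k+1)$, with the free Lie ring on $x_1, \ldots, x_n$ inside the tensor algebra $T(H)$. We omit the sign $\otimes$ in $T(H)$.
\item Homomorphisms and derivations of a commutative ring are applied to matrices entry by entry.
\item For a derivation $\xi$ of a commutative ring, $\iota_{\xi}$ and $L_{\xi}$ denote the contraction and the Lie derivative of differential forms. We use Cartan's formulae
\[ L_{\xi} = d \iota_{\xi} + \iota_{\xi} d, \qquad [L_{\xi}, \iota_{\eta}] = \iota_{[\xi,\eta]}. \]
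\item The standard basis of $\mathfrak{sl}_2$ is
\[ h = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \quad e = \begin{pmatrix} 0 & 1 \\ 0 & 0 \end{pmatrix}, \quad f = \begin{pmatrix} 0 & 0 \\ 1 & 0 \end{pmatrix}. \]
\end{itemize}

\subsection{Johnson homomorphisms and trace maps}

For $l \neq j$, an automorphism of $F_n$ which sends $x_l$ to $x_l x_j^{\pm 1}$ or $x_j^{\pm 1} x_l$, and fixes the other generators, is called a transvection.
The transvections generate the preimage $\SAut F_n$ of $\mathrm{SL}(n,\Z)$ in $\Aut F_n$. (See \cite{Ger}.)
This group contains $\cA_n(1)$, and it acts transitively on the primitive elements of $F_n$ for $n \geq 2$.

For $\sigma \in \cA_n(k)$, let $P_i \in \cL_n(k+1)$ be the class of $x_i^{-1} x_i^{\sigma}$. Then
\[ \tau_k(\sigma) = \sum_{i=1}^n x_i^* \otimes P_i, \]
where $x_1^*, \ldots, x_n^*$ is the dual basis of $H^*$.
For $w \in T(H)$ without constant term, define $\partial_i(w) \in T(H)$ by $w = \sum_i x_i \, \partial_i(w)$.
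The trace map is given by
\[ \Tr_k \Big( \sum_{i=1}^n x_i^* \otimes P_i \Big) := \sum_{i=1}^n \partial_i(P_i) \in \cC_n(k). \]

\begin{thm}[\cite{BGLM, S12, Dar}]\label{T-stable}
Let $k \geq 2$. Then $\Img(\tau_k) \subset \Ker(\Tr_k)$ for any $n$.
If $n \geq k+2$, then equality holds and $\Tr_k$ is surjective.
\end{thm}

\subsection{Differential forms modulo $m$}\label{Ss-forms}

Consider differential forms with polynomial coefficients in variables $z_1, \ldots, z_N$.
They are graded by $\Z^N$, where both $z_i$ and $dz_i$ have the $i$-th unit vector as multidegree.
The differential $d$ preserves this grading.
For a polynomial form $\alpha$ over $\Z$ and an integer $m \geq 2$, let $\kappa_m(\alpha)$ be the reduction modulo $m$ of the sum of the terms of $\alpha$ whose multidegree lies in $m\Z^N$.

Let $q$ be a power of a prime $p$, and let $K_q$ be the localization of $(\Z/q\Z)[z_1, \ldots, z_N]$ at the prime ideal $(p)$.
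The polynomials outside $(p)$ are not zero divisors, so $K_q$ contains the polynomial ring.
We say that $\alpha$ is \emph{exact modulo $q$} if it is exact as a form over $K_q$.

\begin{lem}\label{L-exact}
If $\alpha$ is exact modulo $q$ for every prime power $q$ dividing $m$, then $\kappa_m(\alpha)=0$.
\end{lem}
\begin{proof}
Since $m\Z^N \subset q\Z^N$, it is enough to treat $m=q$.
For any polynomial $\varphi$, we have $\varphi^q \equiv \varphi(z_1^q, \ldots, z_N^q)$ modulo $p$, and hence $\varphi^{q^2} \equiv \varphi(z_1^q, \ldots, z_N^q)^q$ modulo $q$.
Thus we can write $\alpha = d(\gamma/\psi)$, where $\gamma$ is a polynomial form and $\psi \notin (p)$ is a polynomial in $z_1^q, \ldots, z_N^q$.
Since $d\psi=0$, we have $\psi \alpha = d\gamma$, and therefore $\psi \, \kappa_q(\alpha) = d \kappa_q(\gamma)$.

On a term of multidegree $\nu$, the operator $d$ is the exterior product with $\sum_i \nu_i \, dz_i/z_i$.
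This vanishes modulo $q$ if $\nu \in q\Z^N$. Hence $\psi \, \kappa_q(\alpha)=0$, and $\kappa_q(\alpha)=0$.
\end{proof}

\section{Flux maps}\label{S-Flux}

In this section, we define the flux maps and show that they vanish on the image of the Johnson homomorphisms.

\subsection{Definition of the flux maps}

Take $3n$ variables $a_i, b_i, c_i$ $(1 \leq i \leq n)$, and set
\[ Z_i := a_i h + b_i e + c_i f. \]
For $u \in \cL_n$, let $u(Z)$ be the traceless matrix obtained by substituting $Z_i$ for $x_i$.
For $D = \sum_i x_i^* \otimes P_i \in H^* \otimes_{\Z} \cL_n(k+1)$ and $v \in \{e,f,h\}$, define derivations $\xi_D$ and $\theta_v$ of the polynomial ring by
\[ \xi_D(Z_i) := P_i(Z), \qquad \theta_v(Z_i) := [v, Z_i]. \]
Note that $\xi_D$ commutes with each $\theta_v$. Set
\[ \mu_0 := \bigwedge_{i=1}^n da_i \wedge db_i \wedge dc_i, \qquad \omega_0 := \iota_{\theta_e} \iota_{\theta_f} \iota_{\theta_h} \mu_0. \]
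The form $\omega_0$ plays the role of the volume form on the quotient of $\mathfrak{sl}_2^n$ by conjugation.
For an odd integer $m \geq 3$, we define the \emph{flux map} by
\[ \Fl_{k,m}(D) := \kappa_m(\iota_{\xi_D} \omega_0). \]
It is a homomorphism from $H^* \otimes_{\Z} \cL_n(k+1)$ to the group of polynomial forms over $\Z/m\Z$.

\begin{thm}\label{T-flux}
For any $n \geq 4$, $k \geq 1$ and odd $m \geq 3$, we have $\Fl_{k,m} \circ \, \tau_k = 0$.
\end{thm}

The rest of this section is devoted to the proof. We fix a power $q$ of an odd prime $p$, and assume $n \geq 2$ unless otherwise stated.

\subsection{A family of representations of $F_n$}\label{Ss-rep}

Let $s$ be a new variable, and let $\cO$ be the localization of $(\Z/q\Z)[s, a_i, b_i, c_i]$ at the prime ideal $(p,s)$.
All homomorphisms, derivations and forms are taken relative to $(\Z/q\Z)[s]$, so that $ds=0$.
Expansion in powers of $s$ gives an embedding $\cO \subset K_q[[s]]$ which commutes with $d$.
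Hence
\begin{equation}\label{eq-coef}
 \text{the coefficient of $s^j$ in an exact form over $\cO$ is exact over $K_q$.}
\end{equation}

Set
\[ X_i := \begin{pmatrix} a_i & b_i \\ c_i & \dfrac{s b_i c_i - a_i}{1+s a_i} \end{pmatrix}, \qquad g_i := I + s X_i. \]
The last entry of $X_i$ is the unique one for which $\det g_i=1$, and $X_i \equiv Z_i$ modulo $s$.
It follows that a derivation $\xi$ of $\cO$ is given by an arbitrary choice of matrices $\xi(X_i)$ such that $\tr(g_i^{-1} \xi(X_i))=0$.
In particular, $\theta_v(X_i) := [v,X_i]$ defines derivations of $\cO$, which reduce modulo $s$ to the derivations $\theta_v$ above.

Define $\rho : F_n \rightarrow \mathrm{SL}(2,\cO)$ by $\rho(x_i) := g_i$, and write $\rho(w) = I + s X(w)$.
If $w \in \Gamma_n(\ell)$ has class $u \in \cL_n(\ell)$, then the Magnus expansion shows that
\begin{equation}\label{eq-magnus}
 \rho(w) \equiv I + s^{\ell} u(Z) \pmod{s^{\ell+1}}.
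\end{equation}

For $\sigma \in \Aut F_n$, send $a_i, b_i, c_i$ to the corresponding entries of $X(x_i^{\sigma})$.
By (\ref{eq-magnus}), this is an invertible linear substitution modulo $s$, so it defines a ring homomorphism $\sigma_* : \cO \rightarrow \cO$.
The determinant condition gives $\sigma_*(X_i) = X(x_i^{\sigma})$, and hence $\sigma_*(X(w)) = X(w^{\sigma})$ for all $w \in F_n$.
Thus $\Aut F_n$ acts on $\cO$, and on the forms over $\cO$.
Since $\theta_v(X(w)) = [v, X(w)]$, this action commutes with each $\theta_v$.

Now set
\[ \mu_i := \frac{da_i \wedge db_i \wedge dc_i}{1+s a_i}, \qquad \mu := \mu_1 \wedge \cdots \wedge \mu_n, \qquad
   \omega := \iota_{\theta_e} \iota_{\theta_f} \iota_{\theta_h} \mu. \]
Then $\omega \equiv \omega_0$ modulo $s$.
The form $s^3 \mu_i$ is the pull-back by $g_i$ of the Haar form $dg_{11} \wedge dg_{12} \wedge dg_{21}/g_{11}$ of $\mathrm{SL}(2)$.
The Haar form is invariant under left and right translations, and under conjugation by $\mathrm{GL}(2)$.
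In particular, $L_{\theta_v} \mu = 0$.

\begin{lem}\label{L-omega}\quad
\begin{enumerate}
\item[$(1)$] $\sigma_* \omega = \omega$ for any $\sigma \in \SAut F_n$.
\item[$(2)$] If $\varphi \in \cO$ is killed by $\theta_e$, $\theta_f$ and $\theta_h$, then $d(\varphi \omega)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A transvection which multiplies $g_l$ by $g_j^{\pm 1}$ changes $\mu_l$ only by terms containing $da_j$, $db_j$ or $dc_j$.
Hence it fixes $\mu$. Since it commutes with each $\theta_v$, it fixes $\omega$.

(2) The form $\mu' := \varphi \mu$ has top degree and is killed by each $L_{\theta_v}$. Thus Cartan's formulae give
\[ d(\varphi \omega) = \big( \iota_{[\theta_e,\theta_f]} \iota_{\theta_h} + \iota_{\theta_f} \iota_{[\theta_e,\theta_h]}
    - \iota_{\theta_e} \iota_{[\theta_f,\theta_h]} \big) \mu'. \]
We have $[\theta_e,\theta_f] = -\theta_h$, $[\theta_e,\theta_h] = 2\theta_e$ and $[\theta_f,\theta_h] = -2\theta_f$.
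So the first term vanishes and the other two cancel.
\end{proof}

\subsection{An invariant primitive of $\omega$}

Here we construct a primitive of $\omega$ which is invariant under $\SAut F_n$ up to exact forms.
We begin with vector fields which expand $\omega$ and move only one of the matrices.

\begin{lem}\label{L-Liou}
For any $i \neq j$, there is a derivation $E_{ij}$ of $\cO$ with the following properties.
\begin{enumerate}
\item[$(1)$] $E_{ij}(X_l)=0$ for $l \neq i$, and the entries of $E_{ij}(X_i)$ involve only $s$ and the variables with index $i$ or $j$.
\item[$(2)$] $L_{E_{ij}} \omega = \omega$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cO_j \subset \cO$ be the local ring defined like $\cO$ from the variables $s, a_j, b_j, c_j$ alone.
Set $Y := X_j - \frac{1}{2} \tr(X_j) I$ and $\Delta := -\det Y$.
Then $Y^2 = \Delta I$. Since $\Delta \equiv a_j^2+b_j c_j$ modulo $s$, it is a unit of $\cO_j$.
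Let $\cO_j'$ and $\cO'$ be the quadratic extensions of $\cO_j$ and $\cO$ obtained by adjoining $\sqrt{\Delta}$.
They are \'{e}tale since $2\Delta$ is a unit, so derivations extend uniquely to them.
The matrices
\[ \pi_{\pm} := \frac{1}{2} \Big( I \pm \frac{Y}{\sqrt{\Delta}} \Big) \]
are complementary idempotents of rank one.
Define derivations $E_+$ and $E_-$ of $\cO'$ by
\[ E_{\pm}(X_i) := \frac{g_i \, \pi_{\pm} X_i \, \pi_{\mp}}{\tr(\pi_{\pm} g_i)}, \qquad E_{\pm}(X_l) := 0 \quad (l \neq i). \]
They are well defined, since the denominator is $1$ modulo $s$ and $\tr(\pi_{\pm} X_i \pi_{\mp})=0$.
From $\theta_v(\pi_{\pm}) = [v,\pi_{\pm}]$, we obtain $\theta_v(E_{\pm}(X_i)) = [v, E_{\pm}(X_i)]$.
Hence $E_{\pm}$ commutes with each $\theta_v$.

We claim that $L_{E_{\pm}} \mu = \mu$. By symmetry, it is enough to consider $E_+$.
Since $\cO_j'$ is semilocal, there is $M \in \mathrm{GL}(2,\cO_j')$ with $M^{-1} \pi_+ M = \mathrm{diag}(1,0)$.
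Let $a$, $b$, $c$ be the $(1,1)$, $(1,2)$, $(2,1)$ entries of $M^{-1} X_i M$.
Since $E_+(M)=0$, the definition of $E_+$ gives
\[ E_+(a) = 0, \qquad E_+(b) = b, \qquad E_+(c) = 0. \]
On the other hand, $dM$ involves only $da_j$, $db_j$ and $dc_j$.
By the conjugation invariance of the Haar form, $\mu$ does not change if its factor $\mu_i$ is replaced by $da \wedge db \wedge dc/(1+sa)$.
This proves the claim.

Finally, set $E_{ij} := \frac{1}{2}(E_+ + E_-)$.
It is invariant under $\sqrt{\Delta} \mapsto -\sqrt{\Delta}$, so it is a derivation of $\cO$, and it satisfies (1).
It commutes with each $\theta_v$ and satisfies $L_{E_{ij}} \mu = \mu$. This gives (2).
\end{proof}

Set $\beta_{ij} := \iota_{E_{ij}} \omega$. By Lemmas \ref{L-omega} and \ref{L-Liou}, we have $d\beta_{ij} = \omega$.

\begin{prop}\label{P-beta}
Let $n \geq 4$ and $\beta := \beta_{12}$. Then $\sigma_* \beta - \beta$ is exact for any $\sigma \in \SAut F_n$.
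\end{prop}
\begin{proof}
First, we show that all the $\beta_{ij}$ agree up to exact forms.
Suppose $i \notin \{i',j'\}$ and $i' \notin \{i,j\}$.
Then $E := E_{ij}$ and $E' := E_{i'j'}$ commute by Lemma \ref{L-Liou} (1), and
\[ d(\iota_E \iota_{E'} \omega) = L_E \iota_{E'} \omega - \iota_E \, d \iota_{E'} \omega = \beta_{i'j'} - \beta_{ij}. \]
Taking $j'=j$, we see that the class of $\beta_{ij}$ modulo exact forms does not depend on $i$.
For $j \neq j'$, we can choose two distinct indices $i, i'$ outside $\{j,j'\}$, since $n \geq 4$.
Hence the class does not depend on $j$ either.

It remains to show that any transvection $\sigma$ fixes this class.
Suppose that $\sigma$ multiplies $x_l$ by $x_j^{\pm 1}$, and choose $i \notin \{l,j\}$.
By Lemma \ref{L-Liou} (1), $\sigma_*$ commutes with $E_{ij}$.
Since it also fixes $\omega$, it fixes $\beta_{ij}$.
\end{proof}

\subsection{Vanishing on the Johnson image}

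\begin{proof}[Proof of Theorem \ref{T-flux}]
Take $\sigma \in \cA_n(k)$, and set $D := \tau_k(\sigma) = \sum_i x_i^* \otimes P_i$.
Let $q$ be a prime power dividing $m$. By (\ref{eq-magnus}),
\[ \sigma_*(X_i) = X_i + g_i X(x_i^{-1} x_i^{\sigma}) \equiv X_i + s^k P_i(Z) \pmod{s^{k+1}}. \]
Let $\beta_0$ be the constant term of $\beta$ in its expansion in powers of $s$. Then
\[ \sigma_* \beta - \beta \equiv s^k L_{\xi_D} \beta_0 \pmod{s^{k+1}}. \]
By Proposition \ref{P-beta} and (\ref{eq-coef}), the form $L_{\xi_D} \beta_0$ is exact over $K_q$.
Since $d\beta_0 = \omega_0$, the form
\[ \iota_{\xi_D} \omega_0 = L_{\xi_D} \beta_0 - d \iota_{\xi_D} \beta_0 \]
is exact modulo $q$. Now Lemma \ref{L-exact} gives $\Fl_{k,m}(D)=0$.
\end{proof}

\section{Derivations with zero trace and non-zero flux}\label{S-Ex}

In this section, we construct a family of elements of $\Ker(\Tr_k)$ and compute some coefficients of their flux.
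We write $\delta := \ad(x_n)$.

\subsection{Derivations with zero trace}

Let $l \geq 1$, and let $G$ be a homogeneous Lie element in $x_2, \ldots, x_n$.
Define a $\Z$-linear map $\varphi \mapsto \langle \varphi \rangle$ from $\Z[u_0, \ldots, u_l]$ to $\cL_n$ by
\[ \langle u_0^{\nu_0} u_1^{\nu_1} \cdots u_l^{\nu_l} \rangle := \ad(\delta^{\nu_1} x_1) \cdots \ad(\delta^{\nu_l} x_1) (\delta^{\nu_0} G). \]
Set $U := u_0 + \cdots + u_l$. Since $\delta$ is a derivation,
\begin{equation}\label{eq-U}
 \langle U \varphi \rangle = \delta \langle \varphi \rangle.
\end{equation}
Consider the element
\[ P_l(G) := \Big\langle \prod_{i=1}^l (U-u_i) \Big\rangle \in \cL_n(\deg G + 2l). \]

\begin{lem}\label{L-tracefree}
The derivation $x_1^* \otimes P_l(G)$ has zero trace.
\end{lem}
\begin{proof}
In the free associative ring on $y_0, \ldots, y_l$, write
\[ \ad(y_1) \cdots \ad(y_l)(y_0) = \sum_{i=0}^l y_i R_i, \]
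where $R_i$ is multilinear in the $y_j$ with $j \neq i$.
Given a monomial $u^{\nu}$, substitute $y_0 = \delta^{\nu_0} G$ and $y_j = \delta^{\nu_j} x_1$ for $j \geq 1$, and denote the value of $R_i$ by $R_i(\nu)$.
We have $\partial_1(\delta^{\nu_0} G)=0$ and $\partial_1(\delta^{\nu_i} x_1) = (-x_n)^{\nu_i}$. Hence
\[ \partial_1 \langle u^{\nu} \rangle = \sum_{i=1}^l (-x_n)^{\nu_i} R_i(\nu). \]
Let $T_i(u^{\nu})$ be the class of the $i$-th summand modulo cyclic permutations, and extend $T_i$ linearly.
By the Leibniz rule, $T_i((U-u_i) u^{\nu})$ is the class of
\[ (-x_n)^{\nu_i} \big( x_n R_i(\nu) - R_i(\nu) x_n \big), \]
which is zero. So $T_i$ vanishes on the multiples of $U-u_i$, and all the $T_i$ vanish on $\prod_{i=1}^l (U-u_i)$.
\end{proof}

\subsection{Restriction to a slice}\label{Ss-slice}

We indicate by a bar the result of setting $b_n=c_n=0$ and $db_n=dc_n=0$, and we write $t := a_n$.
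For $u \in \cL_n$, we abbreviate $\overline{u(Z)}$ to $\overline{u}$. Thus $\overline{x_n} = th$.
Note that each term of $\overline{\alpha}$ is a term of the form $\alpha$.

The derivations $\theta_v$ act on $b_n$ and $c_n$ by
\[ \theta_e(b_n) = -2t, \quad \theta_f(c_n) = 2t, \quad \theta_e(c_n)=\theta_f(b_n)=0, \quad \theta_h(b_n) = 2b_n, \quad \theta_h(c_n) = -2c_n. \]
So in $\overline{\omega_0}$, the differential $db_n$ must be contracted with $\theta_e$, and $dc_n$ with $\theta_f$. This gives
\begin{equation}\label{eq-slice}
 \overline{\omega_0} = \pm 8 t^2 \, dt \wedge \iota_{\eta} \bigwedge_{i=1}^{n-1} da_i \wedge db_i \wedge dc_i, \qquad
 \eta := \sum_{i=1}^{n-1} \Big( b_i \frac{\partial}{\partial b_i} - c_i \frac{\partial}{\partial c_i} \Big).
\end{equation}

Next, for $1 \leq i \leq n-1$ and $j \geq 0$, define operators on $\cL_n$ by
\[ A_i := \ad(\delta x_i)^2, \qquad B_{i,j} := \ad(\delta^2 x_i) \ad(x_i) \ad(\delta^{2j+1} x_i), \qquad B_i := B_{i,0}. \]
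For $n \geq 4$, we also set $C := \ad(\delta^2 x_2) \ad(\delta x_3)$.
The operators $A_i$, $B_{i,j}$ and $C$ raise the degree by $4$, $6+2j$ and $5$ respectively.

\begin{lem}\label{L-ops}
If $\overline{u}$ is a multiple of $h$, then
\[ \overline{A_i u} = -16 t^2 b_i c_i \, \overline{u}, \qquad
   \overline{B_{i,j} u} = 8 (2t)^{2j+3} a_i b_i c_i \, \overline{u}, \qquad
   \overline{C u} = -16 t^3 (b_2 c_3 - b_3 c_2) \, \overline{u}. \]
\end{lem}
\begin{proof}
Set $Z_i^{\pm} := b_i e \pm c_i f$.
For $\nu \geq 1$, the matrix $\overline{\delta^{\nu} x_i}$ is $(2t)^{\nu} Z_i^-$ if $\nu$ is odd, and $(2t)^{\nu} Z_i^+$ if $\nu$ is even.
The assertions follow from
\[ [Z_i^-, h] = -2 Z_i^+, \qquad [Z_i, Z_i^+] = 2 a_i Z_i^-, \qquad [Z_i^-, Z_i^+] = 2 b_i c_i h \]
and $[Z_2^+, Z_3^+] = (b_2 c_3 - b_3 c_2) h$.
\end{proof}

\subsection{The quotient $\Ker(\Tr_k)/\Img(\tau_k)$}

\begin{thm}\label{T-main}
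Let $n \geq 4$, and let $m \geq 3$ be an odd divisor of $k+3n$ such that $k \geq 6nm$.
Set $r := \lfloor (k-6nm)/(4m) \rfloor$.
Then $\Ker(\Tr_k)/\Img(\tau_k)$ maps onto $(\Z/m\Z)^{\binom{r+n-2}{n-2}}$.
In particular, for fixed $n \geq 4$, the set of $k$ with $\Img(\tau_k) = \Ker(\Tr_k)$ has density zero.
\end{thm}
\begin{proof}
Let $\mathcal{R}$ be the set of tuples $\mathbf{r} = (r_2, \ldots, r_{n-1})$ of non-negative integers with sum $|\mathbf{r}| \leq r$.
It has $\binom{r+n-2}{n-2}$ elements.
Take $\varepsilon \in \{0,1\}$ with $\varepsilon \equiv k$ modulo $2$.
For $\mathbf{r} \in \mathcal{R}$, define $j$ by
\begin{equation}\label{eq-deg}
 k = (6n-8)(m-1) + 5 \varepsilon m + 4m |\mathbf{r}| + 2j.
\end{equation}
Then $j$ is an integer since $m$ is odd, and $j \geq 0$ since $k - 4m|\mathbf{r}| \geq 6nm$. Set
\[ G_{\mathbf{r}} := C^{\varepsilon m} \, A_2^{m r_2} \cdots A_{n-1}^{m r_{n-1}} \, B_{2,j} B_2^{m-2} \, B_3^{m-1} \cdots B_{n-1}^{m-1} (x_n), \]
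\[ P_{\mathbf{r}} := P_{2(m-1)}(G_{\mathbf{r}}), \qquad D_{\mathbf{r}} := x_1^* \otimes P_{\mathbf{r}}. \]
By (\ref{eq-deg}), $P_{\mathbf{r}}$ has degree $k+1$. By Lemma \ref{L-tracefree}, $D_{\mathbf{r}} \in \Ker(\Tr_k)$.

\vspace{0.5em}

Let $\lambda_{\mathbf{r}}$ be the coefficient of $h$ in $\overline{P_{\mathbf{r}}}$.
For any $u \in \cL_n$, the coefficient of $h$ in $\overline{\delta u}$ is zero.
So by (\ref{eq-U}), we may replace each factor $U-u_i$ by $-u_i$ in computing $\lambda_{\mathbf{r}}$.
This replaces $P_{\mathbf{r}}$ by $A_1^{m-1} G_{\mathbf{r}}$.
By Lemma \ref{L-ops}, up to a sign and a power of $2$, the polynomial $\lambda_{\mathbf{r}}$ is
\[ t^{\nu} (b_1 c_1)^{m-1} (b_2 c_3 - b_3 c_2)^{\varepsilon m} \prod_{i=2}^{n-1} (a_i b_i c_i)^{m-1} (b_i c_i)^{m r_i}. \]
Since its total degree is $k+1$, we have
\[ \nu = k+1 - (3n-4)(m-1) - 2\varepsilon m - 2m|\mathbf{r}| \equiv k+3n-3 \equiv -3 \pmod{m}. \]

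Let $\Theta$ be the exterior product of $dt$ and all the $da_i$, $db_i$, $dc_i$ with $i \leq n-1$, except $da_1$ and $db_2$.
The field $\xi_{D_{\mathbf{r}}}$ moves only $a_1$, $b_1$ and $c_1$, and $\eta$ does not move $a_1$.
Hence by (\ref{eq-slice}), the coefficient of $\Theta$ in $\overline{\iota_{\xi_{D_{\mathbf{r}}}} \omega_0}$ is $\pm 8 t^2 b_2 \lambda_{\mathbf{r}}$.
In particular, the term
\[ \Theta_{\mathbf{r}} := t^{\nu+2} \, b_2 \, (b_1 c_1)^{m-1} (b_2 c_3)^{\varepsilon m} \prod_{i=2}^{n-1} (a_i b_i c_i)^{m-1} (b_i c_i)^{m r_i} \cdot \Theta \]
occurs in $\iota_{\xi_{D_{\mathbf{r}}}} \omega_0$, and its coefficient is a power of $2$ up to sign.

Counting the differentials, $\Theta_{\mathbf{r}}$ has degree $\nu+3$ in $t$, degree $0$ in $a_1$, $b_n$ and $c_n$, and degree divisible by $m$ in each of the other variables.
So its multidegree lies in $m\Z^{3n}$.
For $\mathbf{r}' \neq \mathbf{r}$, the term $\Theta_{\mathbf{r}}$ does not occur in $\iota_{\xi_{D_{\mathbf{r}'}}} \omega_0$,
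since the total degree in $b_i$ and $c_i$ determines $r_i$.

\vspace{0.5em}

Now consider the homomorphism $\Ker(\Tr_k) \rightarrow (\Z/m\Z)^{\mathcal{R}}$ which sends $D$ to the coefficients of the terms $\Theta_{\mathbf{r}}$ in $\Fl_{k,m}(D)$.
It sends $D_{\mathbf{r}}$ to a unit multiple of the $\mathbf{r}$-th basis vector, so it is surjective.
By Theorem \ref{T-flux}, it vanishes on $\Img(\tau_k)$. This proves the first assertion.

For the second, let $S$ be a finite set of odd primes.
If $k$ is large and $\Img(\tau_k) = \Ker(\Tr_k)$, then no element of $S$ divides $k+3n$.
So these $k$ have upper density at most $\prod_{p \in S} (1-1/p)$, which is arbitrarily small.
\end{proof}

\begin{rem}
The smallest example in this family is given by $m=3$, $\varepsilon=0$, $\mathbf{r}=0$ and $j=2$.
It has degree $k=12n-12$, and $3$ divides $k+3n$.
The same computation shows that $\Img(\tau_k) \neq \Ker(\Tr_k)$ in this degree.
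\end{rem}

\begin{cor}\label{C-stably}
For $n$ and $k$ as in Theorem \ref{T-main}, there is a non-tame automorphism of $N_{n,k+1}$ whose extension to $N_{n',k+1}$ by the identity on the new generators is tame for any $n' \geq k+2$.
\end{cor}
\begin{proof}
Regard $P_{\mathbf{r}}$ as a central element of $N_{n,k+1}$.
Consider the automorphism which sends $x_1$ to $x_1 P_{\mathbf{r}}$ and fixes the other generators.
In any rank, it is tame if and only if $D_{\mathbf{r}} \in \Img(\tau_k)$.
This fails in rank $n$ by the proof above, and holds in rank $n'$ by Theorem \ref{T-stable}.
\end{proof}

\section{Primitive elements of a free nilpotent group}\label{S-Prim}

In this section, we apply the form $\omega$ to primitive elements.
We assume $n \geq 2$, and use Section \ref{S-Flux} with $q=p$ an odd prime.

\subsection{An obstruction to lifting}

Let $\widehat{F}_n$ be the pro-$p$ completion of $F_n$.
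Let $\widehat{\Gamma}_n(\ell)$ and $\Pi$ be the closures in $\widehat{F}_n$ of $\Gamma_n(\ell)$ and of the set of primitive elements of $F_n$.
An element $w \in \widehat{F}_n$ has a class $[w] \in H/pH$, and an element of $\widehat{\Gamma}_n(\ell)$ has a class in $\cL_n(\ell)/p\cL_n(\ell)$.

\begin{lem}\label{L-prim}
Let $\ell \geq 2$, and let $v \in \widehat{\Gamma}_n(\ell)$ have class $u$.
If both $w$ and $wv$ belong to $\Pi$, then $\tr\big([w](Z) \, u(Z)\big) \, \omega_0$ is exact modulo $p$.
\end{lem}
\begin{proof}
The function $\varphi := \tr g_1$ is killed by each $\theta_e, \theta_f, \theta_h$ and by $E_{21}$.
By Lemmas \ref{L-omega} and \ref{L-Liou},
\[ \varphi \omega = L_{E_{21}}(\varphi \omega) = d \iota_{E_{21}}(\varphi \omega). \]
Applying $\SAut F_n$, we see that $\tr \rho(w) \cdot \omega$ is exact for any primitive element $w$ of $F_n$.

The image of $\rho$ modulo $s^{\ell+2}$ is a finitely generated nilpotent group of $p$-power exponent, hence a finite $p$-group.
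So $\rho$ modulo $s^{\ell+2}$ extends to a locally constant homomorphism on $\widehat{F}_n$.
By (\ref{eq-coef}), the coefficient of $s^{\ell+1}$ in $\tr \rho(w) \cdot \omega$ is then exact for any $w \in \Pi$.

Set $W := \rho(v)-I$. By (\ref{eq-magnus}), $W \equiv s^{\ell} u(Z)$ modulo $s^{\ell+1}$.
Since $\det(I+W)=1$ and $2\ell \geq \ell+2$, we have $\tr W \equiv -\det W \equiv 0$ modulo $s^{\ell+2}$. Therefore
\[ \tr \rho(wv) - \tr \rho(w) \equiv \tr W + \tr\big((\rho(w)-I) W\big) \equiv s^{\ell+1} \tr\big([w](Z) \, u(Z)\big) \pmod{s^{\ell+2}}. \]
Multiplying by $\omega$ and taking the coefficient of $s^{\ell+1}$, we obtain the assertion.
\end{proof}

For $j \geq 0$, set
\[ Q_j := A_1 B_{1,j} B_1^{p-3} \, B_2^{p-1} \cdots B_{n-1}^{p-1}(x_n). \]
This is a Lie element of degree $\ell_j := 6(p-1)(n-1)+2j-1$.

\begin{lem}\label{L-Q}
If $2j \equiv 3n-6$ modulo $p$, then $\tr(Z_1 Q_j(Z)) \, \omega_0$ is not exact modulo $p$.
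\end{lem}
\begin{proof}
We have $\tr(Z_1 h) = 2a_1$. By Lemma \ref{L-ops}, up to a sign and a power of $2$, the restriction of $\tr(Z_1 Q_j(Z))$ to the slice is
\[ t^{\nu} \prod_{i=1}^{n-1} (a_i b_i c_i)^{p-1}, \qquad \nu = 3(p-1)(n-1)+2j \equiv -3 \pmod{p}. \]
By (\ref{eq-slice}), each term of $\overline{\omega_0}$ has coefficient $\pm 8$, degree $3$ in $t$, and degree $1$ in each $a_i$, $b_i$, $c_i$ with $i \leq n-1$.
Hence $\kappa_p\big(\tr(Z_1 Q_j(Z)) \, \omega_0\big) \neq 0$, and Lemma \ref{L-exact} applies.
\end{proof}

\begin{thm}\label{T-prim}
Let $n \geq 2$.
\begin{enumerate}
\item[$(1)$] For any $c \geq 12n-13$, there is a primitive element of $N_{n,c}$ which is not the image of a primitive element of $F_n$.
\item[$(2)$] For any odd prime $p$, the set $\Pi$ has Haar measure zero in $\widehat{F}_n$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Take $p=3$ and $j=0$. Then Lemma \ref{L-Q} applies, and $\ell_0 = 12n-13$.
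Choose $v \in \Gamma_n(\ell_0)$ with class $Q_0$.
The elements $x_1 v, x_2, \ldots, x_n$ give a basis of $H$, and hence a basis of $N_{n,c}$.
For $c \geq \ell_0$, any lift of $x_1 v \in N_{n,c}$ to $F_n$ has the form $x_1 v'$, where $v' \in \Gamma_n(\ell_0)$ has class $Q_0$.
By Lemmas \ref{L-prim} and \ref{L-Q}, it is not primitive.

(2) Let $2j \equiv 3n-6$ modulo $p$, and set $\ell := \ell_j$.
For $0 \neq y \in H/pH$, let $V_y$ be the subspace of all $u \in \cL_n(\ell)/p\cL_n(\ell)$ for which $\tr(y(Z) u(Z)) \, \omega_0$ is exact modulo $p$.
By Lemma \ref{L-Q}, $V_{x_1}$ is a proper subspace.
The group $\mathrm{SL}(n,\Z)$ preserves $\omega_0$ and acts transitively on the non-zero elements of $H/pH$.
Hence every $V_y$ is a proper subspace.

Let $w \in \Pi$. By Lemma \ref{L-prim}, the intersection of $\Pi \, \widehat{\Gamma}_n(\ell+1)$ with $w \widehat{\Gamma}_n(\ell)$
lies in a single coset of the preimage of $V_{[w]}$ in $\widehat{\Gamma}_n(\ell)$.
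This preimage has index at least $p$. Hence
\[ \mathrm{vol}\big( \Pi \, \widehat{\Gamma}_n(\ell+1) \big) \leq \frac{1}{p} \, \mathrm{vol}\big( \Pi \, \widehat{\Gamma}_n(\ell) \big). \]
The sets $\Pi \, \widehat{\Gamma}_n(\ell)$ decrease with $\ell$ and contain $\Pi$, and this inequality holds for infinitely many $\ell$.
Therefore $\mathrm{vol}(\Pi)=0$.
\end{proof}

\subsection{The image of the trace map}

Lemma \ref{L-Q} also shows that the last assertion of Theorem \ref{T-stable} fails in large degrees.

\begin{prop}\label{P-onto}
For any $n \geq 2$ and any multiple $k$ of $6$ with $k \geq 12n-12$, the map $\Tr_k$ is not surjective.
\end{prop}
\begin{proof}
Define a homomorphism $\chi$ from $\cC_n(k)$ to the polynomial ring by
\[ \chi(x_{i_1} \cdots x_{i_k}) := (-1)^k \tr\big( \ad(Z_{i_k}) \cdots \ad(Z_{i_1}) \big). \]
Let $P \in \cL_n(k+1)$, and replace $x_i$ by $x_i+z$ for a new letter $z$.
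The part of the result which is linear in $z$ is a combination of brackets $[\cdots[[z,x_{i_1}],x_{i_2}], \ldots, x_{i_k}]$.
Comparing the words which begin with $z$, we see that the coefficient of this bracket is the coefficient of $x_{i_1} \cdots x_{i_k}$ in $\partial_i(P)$.
It follows that the divergence of $\xi_D$ is $\chi(\Tr_k(D))$ for any $D$.
Since $\xi_D$ commutes with each $\theta_v$, and $\omega_0$ is closed, we obtain
\[ \chi(\Tr_k(D)) \, \omega_0 = L_{\xi_D} \omega_0 = d \iota_{\xi_D} \omega_0. \]

Now take $p=3$, and write $k = \ell_j+1$ with $j$ divisible by $3$.
Then $\chi(x_1 Q_j) = 4 \tr(Z_1 Q_j(Z))$.
By Lemma \ref{L-Q}, the class of $x_1 Q_j$ is not in the image of $\Tr_k$.
\end{proof}

\section{Johnson cokernels of a closed surface}\label{S-Surf}

In this section, we consider a closed oriented surface $\Sigma_g$ of genus $g \geq 3$.
Let $\mathfrak{p} = \bigoplus_k \mathfrak{p}(k)$ be the graded Lie algebra over $\Q$ of the lower central series of $\pi_1(\Sigma_g)$, and set $p_k := \dim \mathfrak{p}(k)$.
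Let $\mathfrak{h}_g(k)$ be the space of derivations of $\mathfrak{p}$ of degree $k$ modulo the inner ones.
Let $\mathfrak{m}_g(k) \subset \mathfrak{h}_g(k)$ be the image of the $k$-th rational Johnson homomorphism of the mapping class group of $\Sigma_g$.
We use the following facts.
\begin{itemize}
\item $\mathfrak{p}$ is the quotient of the free Lie algebra on a symplectic basis $\alpha_i, \alpha_i'$ of $H_1(\Sigma_g,\Q)$ by the relation $\sum_i [\alpha_i,\alpha_i']=0$,
      and $\prod_k (1-t^k)^{p_k} = 1-2gt+t^2$ (Labute \cite{Lab}).
\item The center of $\mathfrak{p}$ is trivial (Asada and Kaneko \cite{AK}).
\item The Lie algebra $\mathfrak{m}_g := \bigoplus_{k \geq 1} \mathfrak{m}_g(k)$ is generated by $\mathfrak{m}_g(1)$ (Hain \cite{Hai}).
\end{itemize}
The idea of the next proof, that the Hilbert series of a finitely generated graded algebra diverges at its radius of convergence, is taken from Anick \cite{Ani}.

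\begin{thm}\label{T-surf}
Set $\Lambda := g+\sqrt{g^2-1}$. Then $\dim \mathfrak{m}_g(k) = O\big((\Lambda')^k\big)$ for some $\Lambda'<\Lambda$, and
\[ \dim \mathfrak{h}_g(k)/\mathfrak{m}_g(k) \sim \dim \mathfrak{h}_g(k) \sim (\Lambda^2-1) \frac{\Lambda^k}{k^2}. \]
\end{thm}
\begin{proof}
By Labute's formula and M\"{o}bius inversion, $p_k = \Lambda^k/k + O(\Lambda^{k/2})$.
The derivations of $\mathfrak{p}$ of degree $k$ form the kernel of the surjective map $\mathrm{Hom}(\mathfrak{p}(1), \mathfrak{p}(k+1)) \rightarrow \mathfrak{p}(k+2)$ given by evaluation on the relation.
Using $2g\Lambda = \Lambda^2+1$, we obtain
\[ \dim \mathfrak{h}_g(k) = 2g \, p_{k+1} - p_{k+2} - p_k
   = \frac{\Lambda^{k+2}}{(k+1)(k+2)} - \frac{\Lambda^k}{k(k+1)} + O(\Lambda^{k/2}). \]
This gives the asymptotic formula for $\mathfrak{h}_g(k)$, and shows that $\sum_k \Lambda^{-k} \dim \mathfrak{m}_g(k)$ converges.

Let $d_k$ be the dimension of the degree $k$ part of the enveloping algebra of $\mathfrak{m}_g$.
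By the Poincar\'{e}-Birkhoff-Witt theorem,
\[ \sum_{k \geq 0} d_k \Lambda^{-k} = \prod_{k \geq 1} (1-\Lambda^{-k})^{-\dim \mathfrak{m}_g(k)} < \infty. \]
Hence $d_N < \Lambda^N$ for some $N \geq 1$. Set $\Lambda' := d_N^{1/N}$.
By Hain's theorem, the enveloping algebra is generated in degree one, so $d_{k+l} \leq d_k d_l$ for all $k$ and $l$.
Therefore $\dim \mathfrak{m}_g(k) \leq d_k = O\big((\Lambda')^k\big)$, and the formula for the cokernel follows.
\end{proof}

\end{document}
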